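\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{claim}[equation]{Claim}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\numberwithin{equation}{section}
\newenvironment{proof}[1][Proof]{\par\noindent{\em #1: }}{\hfill$\Box$\par\medskip}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Zf}{\mathcal Z_f}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\PP}[1]{\mathbb P\{#1\}}
\renewcommand{\phi}{\varphi}
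\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Transportation to random zeroes\\ at the rate of the hole probability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an invariant partition of the plane into open cells of equal area, one for each zero of the Gaussian entire function. The probability that the cell containing a given point reaches farther than $R$ from its zero equals
\[
\exp\bigl(-\tfrac{e^2}4R^4+O(R^2\log R)\bigr).
\]
The probability that a disk of radius $R$ has no zeroes is of the same form, so both the power $4$ and the constant $e^2/4$ are optimal. This answers a question of Nazarov, Sodin and Volberg. We also remove the logarithmic factor from their theorem on modified basins of the gradient flow.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $\Zf$ be the zero set of the Gaussian Entire Function (G.E.F.)
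\[
f(z)=\sum_{k\ge0}\xi_k\frac{z^k}{\sqrt{k!}}\,,
\]
whose coefficients $\xi_k$ are independent standard complex Gaussians. This point process is invariant under the isometries of the plane and has intensity $1/\pi$. A {\em transportation} to $\Zf$ is a random measurable map $T\colon\C\to\Zf$ all of whose fibres have area $\pi$. We ask how small $\PP{|T(z)-z|>R}$ can be for an invariant $T$.

This probability is at least the {\em hole probability}, that is, the probability that $f$ has no zeroes within distance $R$ of $z$. Sodin and Tsirelson \cite{ST3} showed that the logarithm of the hole probability is of order $-R^4$. Nishry \cite{Ni} found its asymptotics $-\frac{e^2}4R^4$; see also Ghosh and Nishry \cite{GN}.

In the other direction, Sodin and Tsirelson \cite{ST2} obtained sub-Gaussian tails from Hall's marriage lemma. A modification of their proof gives $e^{-cR^4/\log R}$ \cite[Section~2.1]{NS}, which, to our knowledge, has remained the best bound. Nazarov, Sodin and Volberg \cite{NSV} studied the transportation by the gradient flow of the potential
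\[
U(z)=\log|f(z)|-\tfrac12|z|^2 .
\]
After cutting the tentacles off its basins, they reached $e^{-cR^4(\log R)^{-3/2}}$. They asked whether some transportation achieves $e^{-cR^4}$ \cite[Question~12.1]{NSV}. The version for matchings with a lattice is posed in \cite{NS}. It is posed again by Elboim, Spinka and Yakir \cite{ESY}, who solved the corresponding problem for independently perturbed lattices.

\medskip
We show that the hole probability is attained, including the constant in the exponent. Below, $|A|$ is the area of a set $A$, $D(w,r)$ is an open disk, and $\D=D(0,1)$. The letters $C$ and $c$ stand for positive absolute constants.

\begin{theorem}[optimal transportation]\label{th.main}
There are pairwise disjoint open sets $\cC(a)$, $a\in\Zf$, which depend measurably on $\Zf$ alone, commute with the isometries of the plane, and have the following properties.

\smallskip\noindent
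(i) Almost surely, $|\cC(a)|=\pi$ for all $a$, and the sets $\cC(a)$ cover $\C$ up to a locally finite union of segments and circular arcs.

\smallskip\noindent
(ii) Let $T(z)$ be the zero whose cell contains $z$. For $z\in\C$ and $R\ge2$,
\[
\PP{\cC(T(z))\not\subset D(T(z),R)}\le\exp\bigl(-\tfrac{e^2}4R^4+CR^2\log R\bigr).
\]
On the other hand, every transportation $T$ satisfies
\[
\PP{|T(z)-z|>R}\ge\exp\bigl(-\tfrac{e^2}4R^4-CR^2\log R\bigr).
\]
\end{theorem}

\begin{corollary}[matching with the lattice]\label{cor.lattice}
There is a random bijection $\Theta\colon\sqrt\pi\,\Z^2\to\Zf$ such that the joint law of $(\Zf,\Theta)$ is invariant under the lattice shifts and
\[
\PP{|\Theta(0)|>R}=\exp\bigl(-\tfrac{e^2}4R^4+O(R^3)\bigr),\qquad R\to\infty .
\]
\end{corollary}

Let $B(a)$ be the {\em basin} of a zero $a$: the set of points carried to $a$ by the flow $\dot Z=-\nabla U(Z)$. The next result replaces the factor $(\log R)^{-3/2}$ in \cite[Theorem~1.7]{NSV} by one that does not depend on $R$.

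\begin{theorem}[modified basins]\label{th.basins}
For $0<\eps<1$, there are pairwise disjoint open sets $B'(a)\ni a$ of area $\pi$ that cover $\C$ up to a null set and satisfy $|B(a)\cap B'(a)|\ge\pi-\eps$. The set $B'_z$ containing a given point $z$ satisfies, for $R\ge2$,
\[
e^{-CR^4}\le\PP{\diam B'_z>R}\le C(\eps)\exp\bigl(-cR^4(\log\tfrac3\eps)^{-3/2}\bigr).
\]
\end{theorem}

The constant $e^2/4$ comes from a deterministic inequality. Write $A_{+t}=\{z\colon\dist(z,A)<t\}$, and define the {\em energy} of a function $v\ge0$ in a set $G$ by
\[
I(v;G)=\frac1{2\pi}\int_G\bigl(|\nabla v|^2+4v\bigr).
\]
An integral with no measure indicated is taken with respect to area.

\begin{theorem}[energy inequality]\label{th.energy}
Let $A\subset\C$ be a non-empty compact set. Let $v$ be a $C^2$-function near $\overline{A_{+4}}$ with $v\ge0$ and $\Delta v\le2$, and let $\mu$ be the measure with density $(2-\Delta v)/2\pi$. If $I(v;A_{+4})<e^2/4$, then
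\[
\pi\mu(A)<|A_{+1}|\qquad\text{and}\qquad|A|<\pi\mu(A_{+1})\,.
\]
\end{theorem}

The constant is sharp. Consider the function equal to $\frac12|z|^2-e\log_+|z|$ for $|z|\le\sqrt e$ and to $0$ elsewhere. It has energy $e^2/4$, and its measure $\mu$ does not charge $\D$. Smooth it, rescale, and take $A=\{0\}$. Thus a round hole is the cheapest violation of Hall's condition. Bounds for the transportation distance in terms of potentials, without sharp constants, can be found in \cite{ST,SW}.

\medskip
We prove Theorem~\ref{th.energy} in Section~3. In Section~4 we show that a rescaled and smoothed version of $-U$ has energy less than $e^2/4$, outside an event about as rare as the hole. The energy is a form of the rate function of Zeitouni and Zelditch \cite{ZZ}, and the extremal function above corresponds to the limiting measure found in \cite{GN}. We do not use these results. Instead, we bound a covariance determinant by a Vandermonde minor, as in \cite[Section~5]{NSV} and \cite{Ni}, and take negative moments, as in \cite{BNPS}.

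In Section~5 we pass from Hall's condition at one scale to Hall's condition in the whole plane. The use of a slowly varying random scale for this purpose comes from \cite{ST2}; see also \cite{ESY}. In Section~6 we select the partition by minimizing a mean cost, in the spirit of Huesmann and Sturm \cite{HS}. The gradient flow is needed only in Section~7.

\section{Preliminaries}

\subsection{Basic facts about the potential}

Let $n$ be the counting measure of $\Zf$, so that $\Delta U=2\pi n-2$. The law of $U$ is invariant under the isometries of $\C$. We need the following bound \cite[Lemma~4.1]{NSV}:
\begin{equation}\label{eq.max}
\PP{\max\nolimits_{|z|\le\rho}U>M}\le C\rho^2e^{-ce^{2M}},\qquad\rho\ge1,\ M>0 .
\end{equation}

Almost surely, $U$ is determined by $\Zf$. Indeed, Jensen's formula expresses the difference between $U(z)$ and the mean of $U$ over $D(z,t)$ through the zeroes. As $t\to\infty$, this mean tends to $\Ex U(0)$ in $L^2(\mathbb P)$, because the covariance of $U(z)$ and $U(w)$ tends to $0$ as $|z-w|\to\infty$.

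\subsection{The hole probability (the lower bound)}

The following known estimate \cite{ST3,Ni} gives the lower bounds in Theorems~\ref{th.main} and~\ref{th.basins} and in Corollary~\ref{cor.lattice}.

\begin{lemma}\label{l.hole}
For $R\ge2$, $\ \PP{\dist(0,\Zf)>R}\ge\exp\bigl(-\frac{e^2}4R^4-CR^2\log R\bigr)$.
\end{lemma}

\begin{proof}
There are no zeroes in $\{|z|\le R\}$ if $|\xi_0|\ge1$ and $|\xi_k|^2\le k!\,R^{-2k}(k+1)^{-4}$ for all $k\ge1$. Put $X=eR^2$. Since $1-e^{-x}\ge(1+1/x)^{-1}$ and $k!\ge(k/e)^k$, minus the logarithm of the probability of this event is at most
\[
1+\sum_{k\ge1}\log\bigl(1+(k+1)^4(X/k)^k\bigr)\le\int_0^Xx\log\frac Xx\,dx+CX\log X .
\]
The integral equals $X^2/4$.
\end{proof}

\section{Proof of the energy inequality}

Put $I=I(v;A_{+4})$ and $d(z)=\dist(z,A)$. By Green's formula,
\begin{equation}\label{eq.green}
\int\nabla v\cdot\nabla\phi=2\pi\int\phi\,d\mu-2\int\phi\,,\qquad\phi\in H^1_0(A_{+4}).
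\end{equation}
We assume that one of the two inequalities in the theorem fails, and prove that $I\ge e^2/4=1.8472\ldots$ Test functions that depend only on a distance go back to the method of interior parallels of Makai and P\'olya.

\subsection{Excess of mass}

Suppose that $\pi\mu(A)\ge|A_{+1}|=\pi b^2$. Note that $b\ge1$. Let $W(t)=|\{t<d<1\}|$. The Brunn--Minkowski inequality gives $|A_{+t}|\le\pi(b-1+t)^2$, whence
\[
W(t)\ge\pi(1-t)(2b-1+t),\qquad0\le t\le1 .
\]
For a bounded function $g\ge0$, put $\phi=\int_{\min(d,1)}^1g(t)\,dt$. Then \eqref{eq.green} yields
\[
\int\nabla v\cdot\nabla\phi\ge2\int_0^1g(t)W(t)\,dt .
\]
We use this twice.

First, let $g(t)=t$, so that $\phi=\frac12(1-d^2)_+$. The function $\phi+\frac12|z|^2$ is convex, so $\Delta\phi\ge-2$. Since $v\ge0$, we get $\int\nabla v\cdot\nabla\phi\le2\int_{A_{+4}}v$. Therefore
\[
\frac2\pi\int_{A_{+4}}v\ge2\int_0^1t(1-t)(2b-1+t)\,dt=\frac{2b}3-\frac16\,.
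\]

Next, let $g=1/W$ on $[0,\frac12]$ and $g=0$ elsewhere. Then $\int\nabla v\cdot\nabla\phi\ge1$, while
\[
\int|\nabla\phi|^2=\frac1{W(\frac12)}-\frac1{W(0)}\le\frac1{\pi(b-\frac14)}-\frac1{\pi b^2}=\frac{(b-\frac12)^2}{\pi b^2(b-\frac14)}\,.
\]
Put $x=b-\frac12\ge\frac12$. By the Cauchy--Schwarz inequality,
\[
\frac1{2\pi}\int_{A_{+4}}|\nabla v|^2\ge\frac{(x+\frac12)^2(x+\frac14)}{2x^2}\ge\frac x2+\frac58+\frac1{4x}\,.
\]
Adding the two bounds, we get $I\ge\frac{7x}6+\frac1{4x}+\frac{19}{24}\ge\frac{15}8>\frac{e^2}4$.

\subsection{Deficit of mass: small sets}

For the rest of the section,
\[
\pi\mu(A_{+1})\le|A|=\pi\alpha^2,\qquad\diam A=2s .
\]
The isodiametric inequality gives $\alpha\le s$. We call $A$ {\em small} if
\begin{equation}\label{eq.small}
\alpha\le\tfrac13\ \text{ and }\ s\le\tfrac\pi6,\qquad\text{or}\qquad\alpha\le\tfrac16\ \text{ and }\ s\le\tfrac1{\sqrt2}\,.
\end{equation}
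For small sets, the gain from the width of $A$ is linear in $s$, and the loss from the mass $\mu(A_{+1})$ is almost quadratic in $\alpha$. To make this precise, put
\[
\varrho(s)=\sqrt{1-s^2}\,\bigl(1+\tfrac2\pi\arcsin s\bigr),\qquad H(p)=\bigl(p+\tfrac12p^2\bigr)\log\tfrac1p+p^2 .
\]
Differentiating twice, one sees that $\log\varrho$ is concave. Its values at $0,\frac13,\frac\pi6,\frac1{\sqrt2}$ are $0$, $0.1369\ldots$, $0.140\ldots$, $0.0588\ldots$ Hence
\begin{equation}\label{eq.rho}
\log\varrho(s)\ge0.136\min(3s,1)\ \text{ on }[0,\tfrac\pi6],\qquad\log\varrho(s)\ge0.058\ \text{ on }[\tfrac\pi6,\tfrac1{\sqrt2}].
\end{equation}

\begin{lemma}\label{l.small}
If $\alpha\le\frac13$ and $s\le\frac1{\sqrt2}$, then $I\ge e^2\bigl(\frac14+\log\varrho(s)-H(\alpha^2/e)\bigr)$.
\end{lemma}

\begin{proof}
We use $\alpha$ only through the inequality $\mu(A_{+1})\le\alpha^2$. So we may assume that $\alpha>0$ and obtain the case $\alpha=0$ as a limit.

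Choose coordinates so that $\pm s\in A$, and let $G=D(s,1)\cup D(-s,1)\subset A_{+1}$. The function $2\arctan(z/\sqrt{1-s^2})$ maps $G$ onto a vertical strip of width $\pi+2\arcsin s$ centered at $0$. Hence there is a conformal map $\Psi\colon\D\to G$ with $\Psi(0)=0$ and $\Psi'(0)=\varrho=\varrho(s)\in[1,2]$.

Put $M=\log(\varrho/\alpha)$, $\lambda=eM$, and $E=\Psi(\frac\alpha\varrho\D)$. The area formula gives $|E|\ge\pi\alpha^2$, and the Schwarz lemma gives $E\subset2\alpha\D$. Let
\[
\phi=e\min\bigl(M,\,-\log|\Psi^{-1}|\bigr)\ \text{ in }G,\qquad\phi=0\ \text{ outside }G,
\]
and let $w=v+\phi$. We have $\int|\nabla\phi|^2=2\pi e^2M$ and $3\D\subset A_{+4}$. Thus, by \eqref{eq.green},
\begin{equation}\label{eq.w}
I(w;3\D)=I(v;3\D)+2\int\phi\,d\mu+e^2M\le I+2\lambda\alpha^2+e^2M .
\end{equation}

We now make $w$ vanish on $\partial(3\D)$. Let
\[
w_1=\min\Bigl(\lambda,\ 9\log\frac3{|z|}-\frac{9-|z|^2}2\Bigr),\qquad|z|\le3 .
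\]
Since $9\log\frac3{2\alpha}-\frac92\ge e\log\frac2\alpha\ge\lambda$, we have $w_1=\lambda$ on $E$. Also, $\Delta w_1\le2$, and both $w_1$ and $\nabla w_1$ vanish on $\partial(3\D)$. Integration by parts then shows that $I(w_1+g;3\D)\ge I(w_1;3\D)$ for every $g\ge0$ in $H^1(3\D)$. The energies of $\max(w,w_1)$ and $\min(w,w_1)$ add up to those of $w$ and $w_1$. So the energy of $\min(w,w_1)$ does not exceed $I(w;3\D)$.

The function $\min(w,w_1)$ belongs to $H^1_0(3\D)$ and equals $\lambda$ on $E$. Let $u(|z|)$ be its symmetric decreasing rearrangement. Then $u=\lambda$ on $[0,\alpha]$, and the P\'olya--Szeg\H o inequality gives
\[
I(w;3\D)\ge2\lambda\alpha^2+\int_\alpha^3(u'^2+4u)\,t\,dt .
\]
Put $Q=e+\alpha^2$ and $y=Q-t^2$. Since $tu'^2+4tu\ge-2(yu)'-y^2/t$, the last integral is at least $2e\lambda-\int_\alpha^{\sqrt Q}y^2\,dt/t$. Combining this with \eqref{eq.w} and writing $p=\alpha^2/e$, we get
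\begin{align*}
I&\ge e^2M-\int_\alpha^{\sqrt Q}\frac{(Q-t^2)^2}t\,dt\\
&=e^2\Bigl(\frac14+\log\varrho-\bigl(p+\tfrac12p^2\bigr)\log\frac1p-\frac{(1+p)^2}2\log(1+p)+\frac p2\Bigr).
\end{align*}
It remains to note that $\frac12(1+p)^2\log(1+p)-\frac p2\le p^2$ for $0\le p\le\frac12$.
\end{proof}

The ratio $H(\alpha^2/e)/\alpha$ increases on $(0,\frac13]$, and $H(\frac1{9e})=0.1350\ldots$ Thus $H(\alpha^2/e)\le0.136\cdot3\alpha$ for $\alpha\le\frac13$. Also, $H(\alpha^2/e)<0.048$ for $\alpha\le\frac16$. By \eqref{eq.rho}, the inequality $\alpha\le s$, and Lemma~\ref{l.small}, we have $I\ge e^2/4$ for every small set.

\subsection{Deficit of mass: large sets}

Put $\alpha_*=\max(\alpha,2s/\pi)$. If \eqref{eq.small} fails, then
\begin{equation}\label{eq.large}
\alpha_*\ge\tfrac13\ \text{ and }\ \alpha\ge\tfrac16,\qquad\text{or}\qquad\alpha_*\ge\tfrac{\sqrt2}\pi>0.45 .
\end{equation}

\begin{lemma}\label{l.per}
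For almost every $t>0$, the length of $\{d=t\}$ is at least
\[
2\pi\bigl(t+\min(\alpha_*,\alpha+t)\bigr).
\]
\end{lemma}

\begin{proof}
By the Brunn--Minkowski and isoperimetric inequalities, the length of $\partial A_{+t}$ is at least $2\pi(t+\alpha)$. If $A_{+t}$ is connected, Crofton's formula shows that this length is also at least the perimeter of the convex hull of $A_{+t}$, and hence at least $2\pi t+4s$.

Suppose that $A_{+t}$ is disconnected. Except for one value of $t$, the set $A$ then splits into two non-empty compact sets at distance greater than $2t$. Let their areas be $\pi\alpha_1^2$ and $\pi\alpha_2^2$. The first estimate, applied to each of them, gives the lower bound $2\pi(2t+\alpha_1+\alpha_2)\ge2\pi(2t+\alpha)$.
\end{proof}

Define the weight
\[
k=1.39\ \text{ on }(0,\tfrac12),\quad k=1.36\ \text{ on }\bigl(1,\sqrt{11/8}\,\bigr),\quad k=0.53\ \text{ on }\bigl(\sqrt{11/8},\sqrt2\,\bigr),
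\]
and $k=0$ elsewhere.

\begin{lemma}\label{l.rays}
$\displaystyle I\ge\frac1\pi\int_{\C\setminus A}k(d(z))$.
\end{lemma}

\begin{proof}
Fix a small $\eps>0$ and a finite $\frac\eps2$-net $S\subset A$. Put
\[
d_S=\dist(\cdot,S),\qquad\phi=\tfrac94\bigl(1-\max(d_S,\eps)\bigr)_+ .
\]
This function vanishes outside $A_{+1}$ and takes its maximal value on $\{d_S\le\eps\}\supset A$. Since $\pi\mu(A_{+1})\le|A|$, formula \eqref{eq.green} gives $\int\nabla v\cdot\nabla\phi\le-2\int_{\{d_S>\eps\}}\phi$. Hence
\begin{equation}\label{eq.lagr}
2\pi I\ge\int_{\{\eps<d_S<\sqrt2\}}\bigl(|\nabla v|^2+4v+2\nabla v\cdot\nabla\phi+4\phi\bigr).
\end{equation}

In the Voronoi cell of each point of $S$, use polar coordinates $(t,\theta)$ centered at that point. The cell is convex, so it is given by $t\le\ell(\theta)\le\infty$, and $d_S=t$ there. Fix a ray with $\ell>\eps$, and put $Q=\min(\ell^2,2)$. Let $\gamma(t)=\frac94t$ for $t<1$ and $\gamma(t)=0$ for $t\ge1$. The contribution of this ray to \eqref{eq.lagr} is at least
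\begin{equation}\label{eq.ray}
\int_\eps^{\sqrt Q}\bigl(tv'^2+4tv-2\gamma v'+9t(1-t)_+\bigr)\,dt .
\end{equation}

Let $y=\min(\frac94t,\,Q-t^2)$. Then $y\ge0$, $y'\ge-2t$, and $y(\sqrt Q)=0$. Since $v\ge0$,
\[
\int_\eps^{\sqrt Q}4tv\,dt\ge-2\int_\eps^{\sqrt Q}y'v\,dt\ge2\int_\eps^{\sqrt Q}yv'\,dt .
\]
Completing the square, we see that \eqref{eq.ray} is at least $F(Q)-\frac92\eps^2$, where
\[
F(Q)=\int_0^{\sqrt Q}\Bigl(9t(1-t)_+-\frac{(\gamma-y)^2}t\Bigr)dt .
\]

\begin{claim}\label{c.F}
For $0<Q\le2$, we have $F(Q)\ge\int_0^{\sqrt Q}2t\,k(t)\,dt$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{c.F}]
The right-hand side is a piecewise linear function of $Q$. Its values at the nodes $0,\frac14,1,\frac{11}8,2$ are $0$, $0.3475$, $0.3475$, $0.8575$, $1.18875$.

Put $J(b,Q)=\int_0^1(t^2+bt-Q)_+^2\,dt/t$. If $\tau\in(0,1)$ solves $\tau^2+b\tau=Q$, then
\[
J(b,Q)=\frac{1-\tau^4}4+\frac{2b(1-\tau^3)}3+\frac{(b^2-2Q)(1-\tau^2)}2-2bQ(1-\tau)-Q^2\log\tau .
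\]
This formula gives the following values:
\[
\begin{array}{c|cccc}
(b,Q)&(\frac92,1)&(\frac94,1)&(\frac94,\frac{11}8)&(\frac94,2)\\[2pt]\hline
\tau&0.21221\ldots&0.38019\ldots&0.5&0.68210\ldots\\
J(b,Q)&6.394\ldots&1.150\ldots&0.630\ldots&0.173\ldots
\end{array}
\]

For $0<\ell\le1$,
\[
\frac{F(\ell^2)}{\ell^2}=\frac92-3\ell-\int_0^1\bigl(\tfrac94u-\ell(1-u^2)\bigr)_+^2\,\frac{du}u=\frac92-3\ell-\ell^2J\bigl(\tfrac9{4\ell},1\bigr).
\]
The middle expression is concave in $\ell$. Its values at $0,\frac12,1$ exceed $1.96$, $1.4$, $0.349$, respectively. Hence it exceeds $1.39$ on $[0,\frac12]$, and it exceeds the convex function $0.3475\,\ell^{-2}$ on $[\frac12,1]$.

For $1\le Q\le2$,
\[
F(Q)=\frac32-J\bigl(\tfrac94,Q\bigr)-\Bigl(\frac{Q^2}2\log Q-\frac34Q^2+Q-\frac14\Bigr).
\]
This function is concave. The bracket is less than $0.009$ at $Q=\frac{11}8$ and less than $0.137$ at $Q=2$. Thus the values of $F$ at $1,\frac{11}8,2$ exceed $0.349$, $0.860$, $1.189$, respectively, and the claim follows.
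\end{proof}

Let $\omega$ be the total angular measure of the rays with $\ell>\eps$. Summing over these rays, we get
\[
2\pi I\ge2\int_{\{d_S>\eps\}}k(d_S)-\tfrac92\eps^2\omega .
\]
The parts of these rays with $\frac\eps2<t<\eps$ lie in $A_{+\eps}\setminus A$. So $\frac38\eps^2\omega\le|A_{+\eps}\setminus A|$, which tends to $0$ with $\eps$. The level sets $\{d=t\}$, $t>0$, have zero area, and Fatou's lemma finishes the proof.
\end{proof}

By the coarea formula and Lemmas~\ref{l.per} and~\ref{l.rays},
\[
I\ge1.18875+2\int_0^{\sqrt2}k(t)\min(\alpha_*,\alpha+t)\,dt .
\]
Note that $2\int_1^{\sqrt2}k>0.725$. In the first case of \eqref{eq.large}, we get
\[
I\ge1.18875+1.39\bigl(\tfrac13-\tfrac1{36}\bigr)+\tfrac13\cdot0.725>1.855 .
\]
In the second case,
\[
I\ge1.18875+1.39\,(0.45-0.45^2)+0.45\cdot0.725>1.859 .
\]
Both numbers exceed $e^2/4$. Theorem~\ref{th.energy} is proved. \hfill$\Box$

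\section{Energy of the potential $U$}

For a compactly supported signed measure $\tau$ with bounded density and total mass $0$, put
\[
\cE(\tau)=\iint\log\frac1{|z-w|}\,d\tau(z)\,d\tau(w).
\]
Thus $2\pi\cE(\tau)=\int|\nabla\psi|^2$, where $-\Delta\psi=2\pi\tau$ and $\psi(\infty)=0$. For a disk $D$, let $\sigma_D$ be the area measure on $D$ divided by $\pi$.

\subsection{The determinant estimate}

In the next lemma, a single exceptional event serves all the measures $\sigma$.

\begin{lemma}\label{l.det}
Let $N$ be a large integer and let $0\le\lambda\le N^2$. Put $D=\sqrt N\,\D$ and $V=2\log N-U$. Outside an event of probability at most $2e^{-\lambda}$, we have $V\ge0$ on $2D$ and
\[
2\int V\,d\sigma-\cE(\sigma-\sigma_D)\le\lambda+CN\log N
\]
for all positive measures $\sigma$ on $D$ with mass $N$ and density at most $N^7$.
\end{lemma}

\begin{proof}
Let $\Omega_0$ be the event that $V\ge0$ on $2D$. By \eqref{eq.max}, its complement has probability at most $e^{-N^2}$.

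Fix distinct points $z_1,\dots,z_N\in D$, and put $\zeta_j=f(z_j)e^{-|z_j|^2/2}$. The covariance matrix $\Gamma$ of these variables is the Gram matrix of the vectors $\bigl(e^{-|z_j|^2/2}z_j^k/\sqrt{k!}\bigr)_{k\ge0}$. Keeping only the first $N$ coordinates, we get
\[
\det\Gamma\ge\mathcal D(z):=e^{-\sum|z_j|^2}\prod_{i<j}|z_i-z_j|^2\Big/\prod_{k<N}k!\,.
\]
The joint density of the $\zeta_j$ is at most $\pi^{-N}/\det\Gamma$. Also, $e^{V(z_j)}=N^2/|\zeta_j|$, and $|\zeta_j|\le N^2$ on $\Omega_0$. With $\beta=1-\frac1N$, it follows that
\[
\Ex\Bigl[\mathbf 1_{\Omega_0}\mathcal D(z)\,e^{2\beta\sum V(z_j)}\Bigr]\le\Bigl(\frac1\pi\int_{|\zeta|\le N^2}\Bigl(\frac{N^2}{|\zeta|}\Bigr)^{2\beta}\Bigr)^N=N^{5N}.
\]
Let $X$ be the average of the expression in square brackets over $z\in D^N$. By Markov's inequality, $X\le N^{5N}e^\lambda$ outside an event of probability at most $e^{-\lambda}$.

Suppose that $\Omega_0$ occurs. Since $\sigma\le\pi N^7\sigma_D$, Jensen's inequality for the probability measure $(\sigma/N)^{\otimes N}$ gives
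\[
\log X\ge2\beta\!\int V\,d\sigma+\beta\!\iint\log|z-w|\,d\sigma\,d\sigma-\int|z|^2d\sigma-\sum_{k<N}\log k!-CN\log N .
\]
On $D$, the logarithmic potential of $\sigma_D$ is $\frac12|z|^2$ plus a constant. Therefore
\[
\iint\log|z-w|\,d\sigma\,d\sigma-\int|z|^2d\sigma=\tfrac12N^2\log N-\tfrac34N^2-\cE(\sigma-\sigma_D).
\]
Finally, $(1-\beta)\int|z|^2d\sigma\le N$ and $\sum_{k<N}\log k!=\frac12N^2\log N-\frac34N^2+O(N\log N)$. Hence
\[
\beta\Bigl(2\int V\,d\sigma-\cE(\sigma-\sigma_D)\Bigr)\le\log X+CN\log N ,
\]
which implies the lemma.
\end{proof}

\subsection{Localization of the energy}

We now choose $\sigma$ depending on the potential. The error caused by the cut-off is absorbed by the linear term of the energy, so no constant is lost.

\begin{lemma}\label{l.loc}
There is an absolute constant $L_0\ge100$ with the following property. Let $L\ge L_0$ and $D=L\D$. Let $v\ge0$ be smooth on $\overline D$, with $\Delta v\le2$ and $\int_Dv\le3$. Then there is a positive measure $\sigma$ on $D$, with mass $L^2$ and density at most $1+\sup_{\frac34D}|\Delta v|$, such that
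\[
I\bigl(v;\tfrac25D\bigr)\le2\int v\,d\sigma-\cE(\sigma-\sigma_D).
\]
\end{lemma}

\begin{proof}
Let $\cA=\frac34D\setminus\frac12D$ and $\cA_1=D\setminus\frac34D$. Take a smooth function $0\le\chi\le1$ that equals $1$ on $\frac12D$, vanishes outside $\frac34D$, and satisfies $|\nabla\chi|^2+|\Delta\chi|\le CL^{-2}$. Put
\[
\theta=\frac1{|\cA_1|}\int v\Delta\chi,\qquad2\pi\tau=-\chi\Delta v+\theta\mathbf 1_{\cA_1},\qquad\sigma=\sigma_D+\tau .
\]
Then $\tau$ has mass $0$ and $|\theta|\le CL^{-4}$. For large $L$, the measure $\sigma$ is positive and has the required density. Put $Y=L^{-2}\int_\cA v^2$.

We have $2\pi\tau=-\Delta(\chi v)+g$, where
\[
g=2\operatorname{div}(v\nabla\chi)-\bigl(v\Delta\chi-\theta\mathbf 1_{\cA_1}\bigr).
\]
Let $-\Delta\psi_1=g$, with $\psi_1(\infty)=0$. The bracket has mean zero. So the identity $\int|\nabla\psi_1|^2=\int g\psi_1$ and the Poincar\'e inequality in $D$ give $\int|\nabla\psi_1|^2\le CY$. Integration by parts gives
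\begin{gather*}
\int\nabla(\chi v)\cdot\nabla\psi_1=\int\chi vg=-\int v^2|\nabla\chi|^2\le0,\\
\int|\nabla(\chi v)|^2=\int\chi^2|\nabla v|^2-\int v^2\chi\Delta\chi .
\end{gather*}
Thus $2\pi\cE(\tau)\le\int\chi^2|\nabla v|^2+CY$. Furthermore,
\[
4\pi\int v\,d\sigma=4\int_Dv+2\int\chi|\nabla v|^2-\int v^2\Delta\chi+2\theta\int_{\cA_1}v .
\]
Subtracting, we obtain
\begin{equation}\label{eq.loc}
2\pi\Bigl(2\int v\,d\sigma-\cE(\tau)\Bigr)\ge\int\chi|\nabla v|^2+4\int_Dv-CY-CL^{-4}\int_{\cA_1}v .
\end{equation}

It remains to bound $Y$. For $x\in\cA$ with $v(x)>0$, let $\rho$ be the largest number in $(0,20]$ such that $\int_{D(x,\rho)}v\ge\rho^4$. Since $\int_Dv\le3$, we have $\rho<2$. By maximality, $\int_{D(x,10\rho)}v\le(10\rho)^4$.

The function $u=\frac12|z-x|^2-v$ is subharmonic. The Riesz decomposition gives the standard bound $\|u\|_{L^2(D(x,5\rho))}\le C\rho^{-1}\|u\|_{L^1(D(x,10\rho))}$. Consequently,
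\[
\int_{D(x,5\rho)}v^2\le C\rho^6\le C\int_{D(x,\rho)}v .
\]
By Vitali's covering lemma, $Y\le CL^{-2}\int_{D\setminus\frac25D}v$. For large $L$, the last two terms in \eqref{eq.loc} are therefore absorbed by $4\int_{D\setminus\frac25D}v$.
\end{proof}

\subsection{Hall's condition in a disk}

\begin{proposition}\label{p.local}
Fix $L\ge L_0$. Let $N$ be a sufficiently large integer, and put $R_N=\sqrt N/L$. Outside an event of probability at most $\exp\bigl(-\frac{e^2}4R_N^4+CN\log N\bigr)$, the following hold:

\smallskip\noindent
(i) $\int_{LR_N\D}|U|\le4R_N^4$;

\smallskip\noindent
(ii) for every non-empty compact set $B\subset\frac13LR_N\D$ and every $R\ge R_N+\frac1N$,
\begin{equation}\label{eq.hall}
\pi n(B)<|B_{+R}|\qquad\text{and}\qquad|B|<\pi n(B_{+R}) .
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{l.det}, choosing $\lambda$ so that the upper bound in it equals $\frac{e^2}4R_N^4-1$. Let $\eta\ge0$ be a smooth radial function with integral $1$, supported in $\frac1N\D$, with $|\Delta\eta|\le CN^4$. Put $\widetilde V=V*\eta$.

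Since $V-\frac12|z|^2$ is superharmonic, $0\le\widetilde V\le V+\frac12N^{-2}$ on $\overline D$. Hence
\[
2\int\widetilde V\,d\sigma-\cE(\sigma-\sigma_D)<\tfrac{e^2}4R_N^4
\]
for all the measures $\sigma$ in that lemma. Taking $\sigma=\sigma_D$, we see that $\int_DV$ and $\int_D\widetilde V$ are less than $\frac{\pi e^2}8R_N^4<3R_N^4$. This gives (i), because $|U|\le V+2\log N$ on $D$. It also gives $|\Delta\widetilde V|\le CN^6$ on $\frac34D$.

Now apply Lemma~\ref{l.loc} to $v(z)=R_N^{-2}\widetilde V(R_Nz)$. Dilate the resulting measure by $R_N$, keeping the values of its density. The dilated measure is admissible in Lemma~\ref{l.det}, and both terms of the functional are multiplied by $R_N^4$. Thus $I(v;\frac25L\D)<e^2/4$.

Theorem~\ref{th.energy} now gives \eqref{eq.hall} with $n*\eta$ in place of $n$ and with $R_N$ in place of $R$. It applies both to $B$ and to $\overline{B_{+1/N}}$. The convolution moves mass by less than $\frac1N$, so (ii) follows.
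\end{proof}

\section{Hall's condition in the plane}

\subsection{The random radius}

Let $K\ge100$ be a large absolute constant, to be fixed in the proof of Proposition~\ref{p.hall}.

\begin{definition}[good pairs]
A pair $(w,R)$, where $w\in\C$ and $R\ge1$, is {\em good} if $\int_{D(w,4KR)}|U|\le4R^4$ and \eqref{eq.hall} holds for all non-empty compact sets $B\subset\overline{D(w,4KR)}$. Otherwise, it is {\em bad}.
\end{definition}

For a given pair, it suffices to test \eqref{eq.hall} on finitely many sets $B$, determined by the zeroes. So this is a Borel condition, and the suprema below are measurable for the completed probability. Put
\[
r_0(z)=\sup_{(w,R)\text{ bad}}\Bigl(R-\frac{|z-w|}{10K}\Bigr)_+,\qquad r(z)=\sqrt{1+r_0(z)^2},
\]
with $\sup\varnothing=0$. Let $r^*=\sup\{r(z)\colon|z|\le4r(z)\}$.

\begin{lemma}\label{l.radius}
For $R\ge2$, outside an event of probability at most $\exp\bigl(-\frac{e^2}4R^4+CR^2\log R\bigr)$,
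\[
r(z)\le\max\Bigl(R,\sqrt{1+|z|^2/100}\,\Bigr)\quad\text{for all }z\in\C,
\]
and consequently $r^*\le R$.
\end{lemma}

\begin{proof}
We may assume that $R$ is large. Put $R_0=\sqrt{R^2-1}$, and use Proposition~\ref{p.local} with $L=\max(100K,L_0)$.

Given $R'\ge R_0$, let $N$ be the largest integer with $R_N+\frac1N\le R'$. Then $R_N\ge R'-C/R'$, and $14KR'<\frac13LR_N$. So the conclusions of the proposition for this $N$ imply that $(w,R')$ is good whenever $|w|\le10KR'$. The sum of the exceptional probabilities over all such $N$ is at most twice its first term, and it satisfies the stated bound.

Outside these events, every bad pair $(w,R')$ has $R'<R_0$ or $|w|>10KR'$. Hence $r_0(z)\le\max(R_0,|z|/10)$, which is the first assertion. If $|z|\le4r(z)$ and $r(z)>R$, then $r(z)^2\le1+0.16\,r(z)^2$. This is impossible for $R\ge2$.
\end{proof}

Thus, almost surely, $r$ is finite and $\frac1{10K}$-Lipschitz, and the disks
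\[
D_a=D(a,r(a)),\qquad a\in\Zf,
\]
form a locally finite family. Every pair $(z,r(z))$ is good, since otherwise $r_0(z)\ge r(z)$. The function $r$ is determined by $\Zf$ and commutes with isometries.

\subsection{A set with the largest deficit}

For a compact set $A$, let $\Omega(A)=\{z\colon\dist(z,A)<r(z)\}$. A zero $a$ lies in $\Omega(A)$ exactly when $D_a$ meets $A$.

\begin{proposition}\label{p.hall}
If $K$ is large enough, then almost surely $|A|\le\pi n(\Omega(A))$ for all compact sets $A$.
\end{proposition}

\begin{proof}
Put $\delta(A)=|A|-\pi n(\Omega(A))$. Suppose that $\delta$ is positive for some compact subset of a closed disk $D_0$. Choose $A$ that maximizes $\delta$ among the compact subsets of $D_0$. The maximum is attained: we may replace $A$ by $D_0\setminus\bigcup_{a\notin\Omega(A)}D_a$, and there are finitely many sets of this form.

Let $d=\dist(\cdot,A)$, and consider the compact set $\Sigma=\{\frac13r\le d\le\frac23r\}$.

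\begin{claim}\label{c.long}
Let $x\in\Sigma$ and $\rho=r(x)$. For $10\rho\le t\le(K-10)\rho$, the set $\Sigma$ meets the annulus $\cA=\{t-4\rho\le|z-x|\le t+4\rho\}$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{c.long}]
On $\overline{D(x,K\rho)}$, we have $0.9\rho\le r\le1.1\rho$. Let $R\le\rho$ be the minimum of $r$ on this disk, attained at a point $y$. The pair $(y,R)$ is good. So \eqref{eq.hall} holds for all non-empty compact subsets of $D=\overline{D(x,t)}$. If $\cA$ misses $\Sigma$, there are two possibilities.

Suppose first that $d>\frac23r$ on $\cA$. Then $A$ misses $\cA$. The set $B=A\cap D$ is non-empty, because $d(x)\le\frac23\rho$, and the set $A'=A\setminus D$ is compact. The set $B_{+R}$ lies in $\Omega(A)$ and is disjoint from $\Omega(A')$. Hence
\[
\delta(A')\ge\delta(A)-|B|+\pi n(B_{+R})>\delta(A),
\]
a contradiction.

Suppose next that $d<\frac13r$ on $\cA$. Then $D$ lies in the convex hull of $A$, so $A'=A\cup D\subset D_0$. Since $\cA\subset\Omega(A)$ and $\Omega(D)\subset D(x,t+2\rho)$, we have
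\[
\Omega(A')\setminus\Omega(A)\subset B:=D\setminus\Omega(A)\subset D(x,t-4\rho).
\]
On $B$ we have $d\ge r\ge R$, so $B_{+R}\subset D\setminus A$. Thus
\[
\delta(A')-\delta(A)\ge|D\setminus A|-\pi n(B)>0 .
\]
The last inequality follows from \eqref{eq.hall} if $B\ne\varnothing$, and from $x\notin A$ if $B=\varnothing$. This is again a contradiction.
\end{proof}

Taking $t=12\rho,24\rho,\dots$ in the claim, we find at least $K/20$ points of $\Sigma$ at mutual distances at least $4\rho$. Join each of them to a nearest point of $A$, and take the point of this segment where $d=\rho/10$. The disks of radius $\rho/10$ around the points so obtained are disjoint, and $0<d<\frac13r$ in each of them. Therefore
\begin{equation}\label{eq.gain}
\bigl|\{0<d\le\tfrac13r\}\cap D(x,Kr(x))\bigr|\ge10^{-3}K\,r(x)^2,\qquad x\in\Sigma .
\end{equation}

Since $r$ is $\frac1{10}$-Lipschitz, there is a Whitney partition of unity subordinate to disks $D(z_j,r(z_j)/20)$, with bounded multiplicity and with second derivatives bounded by $Cr^{-2}$. These bounds do not depend on $K$. Let $\phi$ be the sum of those members of the partition whose disks meet $\{d\le\frac13r\}$. Then $0\le\phi\le1$, $\phi=1$ on $\{d\le\frac13r\}$, $\phi=0$ on $\{d\ge\frac23r\}$, and $|\Delta\phi|\le Cr^{-2}\mathbf 1_\Sigma$. Hence
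\[
\pi n(\Omega(A))\ge\pi\int\phi\,dn=\int\phi+\frac12\int U\Delta\phi\ge|A|+\bigl|\{0<d\le\tfrac13r\}\bigr|-C\int_\Sigma\frac{|U|}{r^2}\,.
\]

By Vitali's lemma, there are finitely many points $x_j\in\Sigma$ such that, with $\rho_j=r(x_j)$, the disks $D(x_j,K\rho_j)$ are disjoint and the disks $D(x_j,3K\rho_j)$ cover $\Sigma$. On the latter disks, $r\ge0.7\rho_j$. The pairs $(x_j,\rho_j)$ are good, so $\int_\Sigma|U|r^{-2}\le C\sum_j\rho_j^2$. Together with \eqref{eq.gain}, this gives
\[
-\delta(A)\ge(10^{-3}K-C)\sum_j\rho_j^2 ,
\]
where $C$ does not depend on $K$. We fix $K$ so large that the right-hand side is non-negative. This contradicts $\delta(A)>0$.
\end{proof}

\section{Proof of the optimal transportation theorem}

\subsection{Fractional transportations}

A {\em rule} is a family of functions $p_a(x)$, $a\in\Zf$, that is jointly measurable in $x$ and $\Zf$ and commutes with translations. A rule is determined by the numbers $p_a(0)$. We regard rules as elements of the Hilbert space with squared norm $\Ex\sum_ap_a(0)^2$.

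For $0<t\le\infty$, let $\mathcal P_t$ be the set of rules such that, almost surely,
\[
0\le p_a\le\mathbf 1_{D_a}\ \text{ and }\ \sum_ap_a=1\ \text{ a.e.},\qquad\int p_a\le\pi\bigl(1+r(a)/t\bigr)^2 .
\]
These sets are convex, bounded and closed, and hence weakly compact. They decrease as $t$ grows.

\begin{lemma}\label{l.frac}
The set $\mathcal P_\infty$ is non-empty. For each of its elements, almost surely $\int p_a=\pi$ for all $a$.
\end{lemma}

\begin{proof}
Fix $t<\infty$ and $w\in\C$. The disks $D_a$ divide $D(w,t)$ into finitely many Borel pieces. By Proposition~\ref{p.hall} and inner regularity, any union of pieces has area at most $\pi$ times the number of disks $D_a$ that meet it. The max-flow min-cut theorem gives functions $0\le p_a^w\le\mathbf 1_{D_a}$ with $\sum_ap_a^w=\mathbf 1_{D(w,t)}$ and $\int p_a^w\le\pi$.

Choose the family with the least $\sum_a\int(p_a^w)^2$. It is unique, so this choice is measurable and commutes with translations. Since $p_a^w=0$ for $|w-a|\ge t+r(a)$, the rule obtained by integrating $p_a^w/(\pi t^2)$ over $w\in\C$ belongs to $\mathcal P_t$. By compactness, $\mathcal P_\infty=\bigcap_{t<\infty}\mathcal P_t\ne\varnothing$.

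For $p\in\mathcal P_\infty$, translation invariance (the mass transport principle) gives
\[
1=\Ex\sum_ap_a(0)=\Ex\sum_{a\in[0,1)^2}\int p_a\le\pi\,\Ex\,n([0,1)^2)=1 .
\]
Hence $\int p_a=\pi$ for all $a$.
\end{proof}

\subsection{The cells}

Consider the cost $\Ex\sum_a|a|^2p_a(0)$ on $\mathcal P_\infty$. It is at most $\Ex(r^*)^2<\infty$. It is affine and, by Fatou's lemma, lower semicontinuous. So it has a minimizer $p$.

For distinct zeroes $a,b$, put
\[
q_{ab}(x,y)=\frac{p_a(x)p_b(y)}{|D_a|+|D_b|}\quad\text{if }x,y\in D_a\cap D_b\text{ and }\langle x-y,a-b\rangle<0,
\]
and $q_{ab}(x,y)=0$ otherwise. Then $q_{ab}(x,y)=q_{ba}(y,x)$, and $\sum_b\int q_{ab}(x,y)\,dy\le p_a(x)$. Therefore the rule
\[
p'_a(x)=p_a(x)+\sum_b\int\bigl(q_{ab}(y,x)-q_{ab}(x,y)\bigr)\,dy
\]
also belongs to $\mathcal P_\infty$. The cost of $p'$ minus the cost of $p$ is
\[
\Ex\sum_{a,b}\int\bigl(|b|^2-|a|^2\bigr)q_{ab}(0,y)\,dy=\Ex\sum_{a,b}\int\bigl(|y-a|^2-|y-b|^2\bigr)q_{ab}(0,y)\,dy .
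\]
The equality is the mass transport principle, and both sides converge absolutely. The average of the two sides is $\Ex\sum_{a,b}\int\langle-y,a-b\rangle\,q_{ab}(0,y)\,dy$. This is negative unless all $q_{ab}$ vanish almost everywhere.

By minimality, they do vanish. Thus, inside $D_a\cap D_b$ and up to null sets, a line perpendicular to $a-b$ separates $\{p_a>0\}$ from $\{p_b>0\}$. The pieces of these lines inside $D_a\cap D_b$, together with the circles $\partial D_a$, form a locally finite family. On each component of the complement of this family, at most one $p_a$ is non-zero, and so that $p_a$ equals $1$.

In particular, every minimizer takes only the values $0$ and $1$. The average of two minimizers is a minimizer, so $p$ is unique. Hence it also commutes with rotations and reflections.

Let $\cC(a)$ be the set of points that have a neighbourhood in which $p_a=1$ almost everywhere. These sets are open and disjoint, they satisfy (i), and $\cC(a)\subset D_a$. If $0\in\cC(a)$, then $|a|<r(a)$, and so $\cC(a)\subset D(a,r^*)$. Lemma~\ref{l.radius} now gives (ii). The lower bound follows from Lemma~\ref{l.hole}. \hfill$\Box$

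\subsection{Matching with the lattice}

Tile the plane by squares $Q_x$ of area $\pi$ centered at the points $x\in\sqrt\pi\,\Z^2$. Join $x$ to a zero $a$ if $|Q_x\cap\cC(a)|>0$. This bipartite graph is locally finite, and the weights $|Q_x\cap\cC(a)|/\pi$ sum to $1$ at every vertex. By the Hall--Rado theorem, the graph has perfect matchings. They form a compact set.

Choose a perfect matching measurably, average its joint law with $\Zf$ over large boxes of lattice shifts, and take a weak limit. This gives an invariant random perfect matching $\Theta$ of the same graph. If $\Theta(0)=a$, then $|a|\le r(a)+2\le4r(a)$, so $|\Theta(0)|\le r^*+2$. Corollary~\ref{cor.lattice} follows from Lemmas~\ref{l.radius} and~\ref{l.hole}. \hfill$\Box$

\section{Modified basins}

We use two results of Nazarov, Sodin and Volberg.

\smallskip\noindent
(A) Almost surely, all gradient curves of $U$ are bounded, and the basins are open sets of area $\pi$ that cover $\C$ up to a null set \cite[Theorems~1.2 and~1.4]{NSV}.

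\smallskip\noindent
(B) Let $\rho$ be large and $\log^2\rho\le M\le\rho^2$. The probability that $\rho^4\D$ contains a curve of diameter at least $\rho/2$ on which $U<-M$ is at most $e^{-c\rho M^{3/2}}$ \cite[Theorem~4.3]{NSV}.

\subsection{Stopping the flow}

We run the gradient flow for a fixed time, and then apply Theorem~\ref{th.main} to the points that have not yet reached a zero.

Let $\Phi_t$ be the flow of $-\nabla U$, defined on the open set of points that do not reach $\Zf$ during $[0,t]$. Backward trajectories are bounded and stay away from the zeroes, so they exist for all times. The divergence of $-\nabla U$ equals $2$ off $\Zf$. Thus $\Phi_t$ is a diffeomorphism of its domain onto $\C\setminus\Zf$, with constant Jacobian $e^{2t}$.

Include $a$ in $B(a)$. For $z\in B(a)$, let $\vartheta(z)$ be the time at which the trajectory of $z$ reaches $a$. This function is finite and continuous, because $\nabla U=(z-a)/|z-a|^2+O(1)$ near $a$. The map $\Phi_t$ sends $\{z\in B(a)\colon\vartheta(z)>t\}$ onto $B(a)\setminus\{a\}$. So this set has area $\pi e^{-2t}$, as was observed in \cite[Section~12.2]{NSV}.

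Put $\tau=\log(3/\eps)>1$ and
\[
B'(a)=\{z\in B(a)\colon\vartheta(z)<\tau\}\ \cup\ \Phi_\tau^{-1}(\cC(a)).
\]
The two parts are open and disjoint. Their areas are $\pi(1-e^{-2\tau})$ and $\pi e^{-2\tau}<\eps$. The sets $B'(a)$ are pairwise disjoint and cover $\C$ up to a null set. Since $a\in B'(a)$, Lemma~\ref{l.hole} gives the lower bound in Theorem~\ref{th.basins}.

\subsection{Probabilistic estimate}

Let $\rho$ be large depending on $\eps$, and put $M=\rho^2/(10\tau)$. By \eqref{eq.max}, (B), and Lemma~\ref{l.radius}, the following hold outside an event of probability at most $C(\eps)e^{-c\rho^4\tau^{-3/2}}$:
\begin{itemize}
\item $U\le M$ on $\overline{4\rho\D}$;
\item there is no curve as in (B);
\item $r(z)\le\max(\rho,1+|z|/10)$ for all $z$.
\end{itemize}

\begin{claim}\label{c.flow}
A piece of a trajectory that has duration at most $\tau$ and passes through a point $x\in3\rho\D$ is contained in $D(x,\rho)$.
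\end{claim}

\begin{proof}
Otherwise, it contains an arc in $\overline{4\rho\D}$ whose endpoints are at distance $\rho$. Follow this arc in the direction of the flow until its distance from the initial point first equals $\rho/2$. Along this part, $U$ decreases by
\[
\int|\dot Z|^2\,dt\ge\frac{(\rho/2)^2}\tau>2M .
\]
So $U<-M$ on the rest of the arc, which has diameter at least $\rho/2$. We have excluded such curves.
\end{proof}

Every point of $B'(a)$ is carried into $D_a$ in time at most $\tau$. Suppose that $0\in B'(a)$. By the claim, $D_a$ meets $\rho\D$, so $|a|\le\rho+r(a)$. Our bound on $r$ then gives $r(a)\le\rho$, whence $D_a\subset3\rho\D$. Applying the claim again, we get $B'(a)\subset D(a,2\rho)$. Taking $\rho=R/4$ and using translation invariance, we obtain the upper bound in Theorem~\ref{th.basins}. \hfill$\Box$

\section{Discussion and questions}

\subsection{Shape of the cells}

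The cells in Theorem~\ref{th.main} need not be connected, and they need not contain their zeroes. The modified basins contain their zeroes, but for them we have found only the order $R^4$ of the exponent.

\begin{question}
What is the best constant in front of $R^4$ in Theorem~\ref{th.basins}? Is it of order $(\log\frac1\eps)^{-3/2}$ as $\eps\to0$?
\end{question}

\subsection{Matchings without extra randomness}

The partition in Theorem~\ref{th.main} is a function of the zeroes. The matching in Corollary~\ref{cor.lattice}, like the one in \cite{ESY}, is obtained by averaging and may use additional randomness.

\begin{question}
Can the matching in Corollary~\ref{cor.lattice} be chosen as a function of $\Zf$?
\end{question}

\end{document}
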